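\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sharpP}{\mathsf{\#P}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\nul}{\varnothing}

\title{Supply Constraints, Excluded Minors,\\ and the Exact Border of Border's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Border's theorem describes the feasible interim allocation rules of a single-item auction by efficiently checkable linear inequalities. Gopalan, Nisan and Roughgarden asked how far it extends, and ruled out an extension to public projects and to three other settings. We answer their question for every setting defined by linear supply constraints, provided that supplies may vary, parts of a market may be deleted, and bidders may be duplicated. Under a circuit-hardness assumption on $\sharpP$, such a setting has a Border's theorem \emph{if and only if} it does not contain arbitrarily large public projects. The positive direction is unconditional and rests on the grid theorem for matroids. It yields exactly optimal Bayesian mechanisms in polynomial time. On the other side of the border, once options may come in several variants, it is hard even to run an optimal mechanism.
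\end{abstract}

\section{Introduction}

A committee receives $n$ applications. The scores are independent random variables with known finite distributions. The committee admits the permitted group with the highest total score, breaking ties lexicographically. What exactly is each applicant's chance of admission? Here are three rules that might define the permitted groups.
\begin{enumerate}
\item Every program, department and school has a quota, in a hierarchy of any depth.
\item Besides the hierarchy, there are ten quotas on arbitrary sets of applicants.
\item The applicants stand in a line, and no two neighbors may both be admitted.
\end{enumerate}
The third rule looks the most innocent. Yet it makes the question $\sharpP$-hard, while the first two allow a polynomial-time answer. Suitable scores reduce the third rule to a choice between all the odd applicants and all the even ones. This is a \emph{public project}: one binary decision in which many people have a stake. We show that, for linear constraints with variable quotas, a hidden decision of this kind is the only thing that can go wrong.

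\subsection{Relevance to Optimal Auctions}

Read ``bidder'' for ``applicant'' and ``virtual value'' for ``score.'' The admission probabilities, conditioned on one's own score, then form an \emph{interim allocation rule}. Bayesian incentive constraints and expected revenue involve only interim rules and interim payments. An auction can therefore be designed with polynomially many variables, provided that we know which interim rules are feasible.

Border~\cite{B91} characterized feasibility for one item. Exact and efficient extensions are known for identical units~\cite{A+12,CKM13} and for additive bidders~\cite{CDW12}. Gopalan, Nisan and Roughgarden~\cite{GNR} formalized the notion of a \emph{generalized Border's theorem} and asked which settings have one. They showed that, unless the polynomial hierarchy collapses, there is none for public projects, single-minded bidders, unit-demand bidders, or graphical matroids. This gave examples on each side, but no criterion separating them.

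\subsection{Summary of Results: Public Projects Are the Only Obstruction}

In our model each bidder receives one of finitely many options, each option consumes some goods, and each good has a supply. A \emph{setting} is any class of such consumption patterns that is closed under deletions, duplication of bidders, and changes of units. Supplies, valuations and independent priors are arbitrary. A market \emph{contains a public project of size $k$} if some additive objective has exactly two optimal outcomes, and these differ for $k$ bidders. Section~\ref{s:prelim} has the formal definitions.

\begin{theorem}\label{t:main}
Let $\Pi$ be a setting.
\begin{enumerate}
\item[(a)] If the public projects in $\Pi$ have bounded size, then $\Pi$ has a generalized Border's theorem. Moreover, in polynomial time one can test an interim rule for feasibility, implement it exactly if it is feasible, compute the optimal expected revenue, and construct and run an exactly optimal mechanism.
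\item[(b)] If they have unbounded size and Hypothesis~\ref{h:hard} holds, then $\Pi$ has no generalized Border's theorem. If in addition $\Pi$ has variants, then no polynomial-time algorithm computes the optimal revenue, and no randomized polynomial-time algorithm runs an optimal mechanism.
\end{enumerate}
\end{theorem}

A \emph{variant} of an option consumes the same goods but may be valued differently. Some such condition is needed in the last sentence, since in single-parameter settings Myerson's auction~\cite{M81} is often easy to run.

\begin{hypothesis}\label{h:hard}
Some function in $\sharpP$ has the following property: for every polynomial $p$, there are only finitely many input lengths $\ell$ at which it is computed by a circuit of size $p(\ell)$ with SAT gates.
\end{hypothesis}

If the polynomial hierarchy does not collapse, then such circuits fail at infinitely many lengths~\cite{KL80,T91}. We assume that they fail at almost all lengths, because an arbitrary setting need not provide hard instances of every size. For the concrete settings of Section~\ref{s:examples}, non-collapse suffices.

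Most of the work is in part~(a). Its hypothesis says that optimality can be checked by reallocating among a few bidders at a time. For a single feasibility constraint that is not enough: graphical matroids have this property and are hard. We use the fact that it holds \emph{for every supply vector}. This forces a matroid built from the consumption vectors to be representable over a fixed finite field and to exclude a planar minor. The matroid grid theorem then cuts the market into pieces that interact through spaces of bounded dimension. Finally, a dynamic program over these pieces counts pairs consisting of a type profile and a locally optimal outcome.

\subsection{Summary of Results: Where the Border Lies}

The tractable side is considerably larger than the known examples suggest. It includes the following settings (Corollary~\ref{c:pos}).
\begin{itemize}
\item Combinatorial auctions with a fixed number of goods in arbitrary supply and bundles of bounded size. There may be any number of asymmetric bidders, with arbitrary valuations for bundles.
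\item Hierarchical quotas together with a fixed number of arbitrary quotas.
\item Markets with any number of goods and bounded demand for each, in which the graph of goods sharing an interested bidder has no long path.
\end{itemize}
For unit-demand and single-minded bidders, the last condition is exactly right (Corollary~\ref{c:paths}).

The theorem has three limitations. The degree of the polynomial in part~(a) depends on the project size and can be enormous. Valuations over a bidder's options are unrestricted, so we do not classify settings whose tractability comes from restricted valuations. Finally, supplies must be free to vary, which excludes classes of matroids. For those we give a separate classification, over any fixed finite field, in which the obstruction is the class of planar graphs (Theorem~\ref{t:matroid}).

\subsection{Related Work}

The closest work is \cite{GNR}. We use its definition of a generalized Border's theorem, its route from such a theorem to an algorithm with an $\mathsf{NP}$ oracle, and its hardness proof for public projects. Our contribution is the converse, the resulting classification, and the hardness of running the mechanism.

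Alaei et al.~\cite{A+12} and Che et al.~\cite{CKM13} characterize feasibility under matroid and paramodular constraints, by inequalities whose right-hand sides are in general hard to evaluate. Lang and Yang~\cite{LY} study Border-like inequalities for several objects. Andreyanov et al.~\cite{AKS26} refine the single-item characterization. Daskalakis and Weinberg~\cite{DW11} treat a fixed number of items with symmetric bidders. Cai et al.~\cite{CDW12b} treat very general settings, but approximately. The description of interim rules through virtual welfare maximizers comes from their work; see also~\cite{GK23}. Fixing a constraint structure and quantifying over its quotas follows Budish et al.~\cite{BCKM13}.

Earlier hardness results for finding or running optimal randomized mechanisms use succinctly described instances or dominant-strategy constraints~\cite{DDT14,LLW26}, or an intractable virtual welfare problem~\cite{CDW13}. Ours uses Bayesian constraints and two explicit types per bidder, and it applies even on a path.

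Several tools come from integer programming. Bria\'nski et al.~\cite{B+22} show that equality systems with short Graver elements have bounded depth. Our systems need not, as deep hierarchies show, because we have no bound on the number of slack variables that an exchange affects. The link between small circuit coefficients and finite fields is known~\cite{ENV22}. Recording partial sums along a branch decomposition is an idea of Cunningham and Geelen~\cite{CG07}.

\section{Preliminaries}\label{s:prelim}

\subsection{Markets and Settings}

A \emph{technology} has a finite set $M$ of goods and bidders $1,\dots,n$. Bidder $i$ has a finite set $O_i$ of options, and option $o$ has a \emph{usage} vector $a_i(o)\in\Q^M$. Each $O_i$ contains a null option $\nul$ of usage zero. A \emph{market} is a technology with a supply vector $b\in\Q^M$ for which the set of feasible outcomes
\[
\F=\Big\{x\in O_1\times\dots\times O_n:\ \sum_i a_i(x_i)\le b\Big\}
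\]
is nonempty. In a combinatorial auction the options are bundles. Negative usages can express lower quotas, or the requirement that one bidder be served only if another is.

An \emph{environment} adds, for each bidder, a finite set $V_i$ of types $t:O_i\to\Q_{\ge0}$ with $t(\nul)=0$, and a rational prior $f_i$ of full support on $V_i$. Types are independent. All data are listed explicitly, with numbers in binary.

\begin{definition}\label{d:setting}
A \emph{setting} is a class of technologies closed under
\begin{itemize}
\item deleting a good, a bidder, or a non-null option;
\item duplicating a bidder;
\item multiplying all usages of one good by a positive rational.
\end{itemize}
Its markets and environments are all those built on its technologies. It \emph{has variants} if it is also closed under giving a bidder a new option with the same usage as one of her existing options, possibly the null one.
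\end{definition}

\subsection{Interim Rules and Border's Theorems}

An allocation rule maps each type profile $v$ to a random outcome $x\in\F$. Its interim rule is $y_i(t,o)=\Pr[x_i=o\mid v_i=t]$. The feasible interim rules form a polytope $Y$. A mechanism with interim payments $q_i(t)\ge0$ is Bayesian incentive compatible and interim individually rational if
\begin{equation}\label{eq:bic}
\sum_o t(o)y_i(t,o)-q_i(t)\ \ge\ \max\Big\{0,\ \sum_o t(o)y_i(t',o)-q_i(t')\Big\}
\quad\text{for all } i,t,t'.
\end{equation}
It is \emph{optimal} if it maximizes $\sum_{i,t}f_i(t)q_i(t)$ subject to \eqref{eq:bic}. An algorithm \emph{runs} an optimal mechanism if, for each environment, its outputs on the type profiles are distributed as those of some optimal mechanism.

For rational weights $w_i(t,o)$ of either sign, maximizing separately at each profile gives
\begin{equation}\label{eq:h}
\max_{y\in Y}\ \sum_{i,t,o}f_i(t)\,w_i(t,o)\,y_i(t,o)
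\ =\ \E_v\Big[\max_{x\in\F}\sum_i w_i(v_i,x_i)\Big]\ =:\ h(w).
\end{equation}

\begin{definition}[\cite{GNR}]
A \emph{generalized Border's theorem} assigns to each environment a system of linear inequalities with solution set $Y$. Each inequality must have polynomial encoding length, and membership of an inequality in the system must be decidable in polynomial time.
\end{definition}

We use two standard facts about rational polytopes~\cite{GLS}. Vertices have polynomial encoding length if and only if the polytope is defined by inequalities of polynomial encoding length. For such polytopes, exact linear optimization and exact separation are polynomial-time equivalent. Both facts apply to $Y$, since its vertices are interim rules of deterministic allocation rules.

\begin{lemma}\label{l:h}
If $h$ is computable in polynomial time on a family of environments, then the family has a generalized Border's theorem. If it has a generalized Border's theorem, then $h$ is computable in polynomial time with a SAT oracle.
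\end{lemma}

\begin{proof}
For the first claim, take the inequalities $c\cdot y\le\max_{y'\in Y}c\cdot y'$ for all integer vectors $c$ up to a suitable polynomial length. Their right-hand sides are values of $h$. For the second, a SAT oracle finds a violated inequality of the system by prefix search, if there is one. This gives separation, and hence optimization.
\end{proof}

\subsection{Public Projects and Trades}

Identify an outcome with its $0/1$ incidence vector on the pairs $(i,o)$. Every feasible outcome is then a vertex of $\operatorname{conv}\F$.

\begin{definition}
A market \emph{contains a public project of size $k$} if $\operatorname{conv}\F$ has an edge whose endpoints give different options to exactly $k$ bidders.
\end{definition}

A \emph{swap} is an ordered pair $o\to o'$ of distinct options of one bidder $i$. Its vector is $a_i(o')-a_i(o)$. A \emph{trade} on $J\subseteq M$ is a nonempty multiset of swaps whose vectors sum to zero on the goods in $J$. It may contain several swaps of the same bidder. It is \emph{irreducible} if no proper sub-multiset is a trade on $J$.

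\begin{lemma}\label{l:trade}
Suppose a technology in $\Pi$ has an irreducible trade of size $k$ on $J$. Then $\Pi$ has a market with goods $J$ and $k$ bidders, each with at most three options, that contains a public project of size $k$.
\end{lemma}

\begin{proof}
For the $l$th swap $o_l\to o'_l$, take a fresh copy of its bidder and keep only the options $\nul,o_l,o'_l$. Delete all other bidders and the goods outside $J$. Let the supply be the total usage of $(o_1,\dots,o_k)$. The outcomes that give each bidder $l$ one of $o_l,o'_l$ and exhaust every supply span a face of $\operatorname{conv}\F$. By irreducibility, each of them performs all of the swaps or none. So this face is an edge.
\end{proof}

Suppose two nonzero usages of the same good have ratio $\alpha/\beta$ in lowest terms. Take $|\beta|$ swaps between $\nul$ and the first option and $|\alpha|$ swaps between $\nul$ and the second, oriented so that they cancel. By coprimality this is an irreducible trade of size $|\alpha|+|\beta|$ on that good. We call it a \emph{ratio trade}.

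\begin{lemma}\label{l:units}
If all ratio trades have size at most $g$, then the goods can be rescaled in polynomial time so that all usages are integers of absolute value at most $\Delta=g\cdot g!$.
\end{lemma}

\begin{proof}
Rescale each good so that one of its nonzero usages, if it has any, is $\pm g!$.
\end{proof}

\section{Settings Without Large Public Projects}\label{s:pos}

Throughout this section, fix a setting whose public projects have size at most $g$, where $g\ge1$. By Lemma~\ref{l:trade}, its irreducible trades have size at most $g$. By Lemma~\ref{l:units}, we may assume that all usages are integers in $[-\Delta,\Delta]$. Polynomial bounds may depend on $g$.

\begin{theorem}\label{t:oracle}
Given an environment and weights $w$, one can compute in polynomial time the interim rule of a deterministic allocation rule that maximizes $\sum_i w_i(v_i,x_i)$ at every profile.
\end{theorem}

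We first deduce the positive half of the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}(a)]
By \eqref{eq:h}, Theorem~\ref{t:oracle} optimizes linear functions over $Y$. Lemma~\ref{l:h} gives a generalized Border's theorem. We also obtain polynomial-time separation for $Y$. Hence we can test feasibility, and we can maximize revenue over $y\in Y$ and payments satisfying \eqref{eq:bic}.

To implement a given $y\in Y$, run the separation algorithm on it. Let $Y'$ be the convex hull of the polynomially many points that Theorem~\ref{t:oracle} returns during this run. These answers are also correct for $Y'$, so the same run shows that $y\in Y'$. Linear programming then writes $y$ as a lottery over the corresponding maximizers. To evaluate a maximizer at a reported profile, apply Theorem~\ref{t:oracle} with the priors concentrated on that profile. The tie-breaking used below is a fixed order on outcomes, so this gives the same maximizer. Charging each type its interim payment completes the mechanism.
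\end{proof}

\subsection{Small Trades Force a Narrow Decomposition}

Associate with bidder $i$ the subspace $L_i=\spn\{a_i(o):o\in O_i\}$ of $\Q^M$, and with good $j$ the line spanned by the unit vector $\mathbf e_j$. Consider a rooted tree whose leaves are the bidders and the goods. For a node $\nu$, let $U_\nu$ be the sum of the subspaces at the leaves below $\nu$, and let $U'_\nu$ be the sum at all other leaves. The \emph{interface} of $\nu$ is $I_\nu=U_\nu\cap U'_\nu$.

\begin{lemma}\label{l:tree}
There is a constant $\omega=\omega(g)$ such that one can find in polynomial time a tree as above in which every node has at most four children and an interface of dimension at most $\omega$.
\end{lemma}

We need two published results. A \emph{branch decomposition} of a finite list of vectors is a tree of maximum degree three whose leaves are the vectors. Each edge splits the list into two parts $X,X'$. The \emph{width} is the largest value of $\dim(\spn X\cap\spn X')$ over the edges. The least possible width is the \emph{branch-width}, and it depends only on the matroid of the list.

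\begin{theorem}[Geelen, Gerards and Whittle~\cite{GGW07}]\label{t:grid}
For every finite field $\mathbb F$ and planar graph $H$, the $\mathbb F$-representable matroids with no minor isomorphic to the cycle matroid of $H$ have bounded branch-width.
\end{theorem}

\begin{theorem}[Oum and Seymour~\cite{OS06}]\label{t:os}
For fixed $\kappa\ge1$, given the rank function of a matroid of branch-width at most $\kappa$, one can find a branch decomposition of width $O(\kappa)$ in polynomial time.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{l:tree}]
Form a list containing the unit vectors $\mathbf e_j$ and, for each bidder, one swap vector for each unordered pair of her options. A \emph{dependence} is a vector $z$ of coefficients whose linear combination of the list is zero. It has a swap part and a unit part, and the swap part determines the unit part. It is \emph{minimal} if it is nonzero with inclusion-minimal support. In that case every dependence supported within its support is a multiple of it.

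\medskip\noindent\emph{Step 1: minimal dependences have small swap parts.}
Scale a minimal dependence $z$ so that its swap part consists of coprime integers. Its unit part is then integral. Let $J$ be the set of goods whose unit vectors have coefficient zero. Take $|z_s|$ copies of each swap $s$, reversed when $z_s<0$. This is a trade on $J$.

A sub-trade on $J$ extends to a dependence supported within the support of $z$. That dependence is a multiple of $z$, and an integer multiple by coprimality. So the trade is irreducible. Hence the swap part of $z$ has $\ell_1$-norm at most $g$, and every coefficient of $z$ has absolute value at most $2\Delta g$.

\medskip\noindent\emph{Step 2: the matroid is representable over a fixed finite field.}
Fix a prime $p>2\Delta g$. If two bases differ by exchanging one element, the ratio of their determinants is, up to sign, a ratio of two nonzero coefficients of a minimal dependence. Neither coefficient is divisible by $p$. The unit vectors form a basis of determinant one, and every basis is reachable from it by exchanges. So no basis has determinant divisible by $p$. Reducing the list modulo $p$ therefore preserves its matroid.

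\medskip\noindent\emph{Step 3: the matroid excludes a planar minor.}
Let $k=2g+1$, and let $H$ be a cycle of length $k$ with every edge doubled. Suppose its cycle matroid is a minor, with parallel pairs $\{s_l,s'_l\}$ for $l=1,\dots,k$. Write $D$ for these $2k$ elements. Each pair is a circuit of the minor, and so is each \emph{transversal}, meaning a set with one element from every pair.

The minor can be obtained by contracting an independent set $C$ and deleting everything outside $C\cup D$. Let $Z$ be the space of dependences supported in $C\cup D$. Since $C$ is independent, restriction to $D$ is injective on $Z$. Its image is the space of dependences of $D$ modulo $\spn C$. Consequently, a member of $Z$ whose support within $D$ is a circuit of the minor is a minimal dependence.

Choose $z\in Z$ whose support within $D$ is $\{s_1,\dots,s_k\}$. For each $l$, choose $u^l\in Z$ whose support within $D$ is $\{s_l,s'_l\}$, scaled to cancel $z$ at $s_l$. For every $S\subseteq\{1,\dots,k\}$, the support of
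\[
z^S=z+\sum_{l\in S}u^l
\]
within $D$ is a transversal. So every $z^S$ is minimal.

The $u^l$ are linearly independent, and hence so are their swap parts. Thus at least $k$ swap coordinates are nonzero in some $u^l$. For a uniformly random $S$, each such coordinate of $z^S$ is nonzero with probability at least $1/2$. Some $z^S$ therefore has at least $k/2>g$ nonzero swap coordinates, contradicting Step~1.

By Theorems~\ref{t:grid} and~\ref{t:os}, we can now find a branch decomposition of the list of width at most some constant $\kappa\ge1$.

\medskip\noindent\emph{Step 4: each bidder can be gathered at one leaf.}
Fix a bidder $i$. An edge of the decomposition two-colors her swaps, which are the edges of the complete graph on $O_i$. A graph or its complement is connected, so the swaps of one color span $L_i$. Orient the edge towards a side whose span contains $L_i$. Every orientation of a tree has a sink, and we assign $i$ to a sink $\mu_i$.

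For each edge incident with $\mu_i$, the span of the side containing $\mu_i$ contains $L_i$. The same holds for all other edges, because that side only grows as we move away from $\mu_i$. So placing every bidder at her assigned node enlarges neither span at any edge.

Next we check that the bidders assigned to one node $\mu$ lie in a common subspace of dimension at most $2\kappa$. If $\mu$ is a leaf, they lie in the span of one vector. Otherwise let $A_1,A_2,A_3$ be the spans of the three branches at $\mu$, allowing one to be zero. Each of these bidders lies in
\[
(A_1+A_2)\cap(A_1+A_3)\cap(A_2+A_3).
\]
Write a vector of this space as $\alpha_1+\alpha_2$ with $\alpha_1\in A_1$ and $\alpha_2\in A_2$. Then $\alpha_1\in A_1\cap(A_2+A_3)$ and $\alpha_2\in A_2\cap(A_1+A_3)$. Each of these two spaces has dimension at most $\kappa$.

Root the decomposition at any node. Hang from each node a binary tree whose leaves are the bidders assigned to it, and hang a leaf for good $j$ from the node of $\mathbf e_j$. Discard the original leaf labels and prune subtrees with no bidder or good. Every node has at most four children, and every interface has dimension at most $2\kappa$.
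\end{proof}

\subsection{Counting Locally Optimal Outcomes}

The obvious dynamic program records, for each subtree, its optimal value as a function of the goods it consumes. That function can take exponentially many forms, even in a multi-unit auction. Instead we guess the outcome and record only what small changes to it would gain. The optimum is unique, so each profile is counted once.

\begin{proof}[Proof of Theorem~\ref{t:oracle}]
Scale $w$ to integers. Number the pairs $(i,o)$ as $1,2,\dots$, and add $2^{-r}$ to the weights of the $r$th pair. Each profile now has a unique optimal outcome, which is also optimal for the original weights.

A non-optimal vertex of a polytope has a better neighbor. Since projects have size at most $g$, an outcome is therefore optimal if and only if no feasible outcome that differs from it for at most $g$ bidders is better.

\medskip\noindent\emph{Labelings.}
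Take the tree of Lemma~\ref{l:tree}. A label of bidder $i$ is an option $o$, and it contributes the vector $a_i(o)$. A label of good $j$ is an integer $\lambda\le b_j$ with $|\lambda|\le n\Delta$, and it contributes $-\lambda\mathbf e_j$. Labelings of all leaves with total contribution zero correspond bijectively to feasible outcomes, with each good labeled by its total usage.

Let $x$ label the leaves below a node $\nu$. For $\mu$ at or below $\nu$, let $\sigma_\mu(x)$ be the total contribution below $\mu$. Call $x$ \emph{admissible} if $\sigma_\mu(x)\in I_\mu$ for all such $\mu$. At the root, admissibility is the same as having total zero. Indeed, the root has interface $\{0\}$, and a zero total puts each $\sigma_\mu(x)$ in both $U_\mu$ and $U'_\mu$.

A \emph{deviation} from an admissible $x$ is an admissible labeling $x'$ of the same leaves that changes at most $g$ bidders, and changes the label of each good by at most $2\Delta g$. Its \emph{shift} is $\sigma_\nu(x')-\sigma_\nu(x)$. This is an integer vector in $I_\nu$ with entries of absolute value at most $4\Delta g$. At the root, the deviations are exactly the feasible outcomes that change at most $g$ bidders.

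\medskip\noindent\emph{Signatures.}
Fix the types $v$ of the bidders below $\nu$ and an admissible labeling $x$. For each possible shift $\delta$ and each $d\in\{0,\dots,g\}$, let $G(\delta,d)$ be the largest gain in weight of a deviation that has shift $\delta$ and changes exactly $d$ bidders. Set it to $-\infty$ if there is no such deviation. The \emph{signature} of $(v,x)$ is the pair $(\sigma_\nu(x),G)$.

There are only polynomially many signatures. A vector in $I_\nu$ is determined by a fixed set of at most $\omega$ coordinates. So $\sigma_\nu(x)$ has at most $(4n\Delta+1)^\omega$ possible values, and $G$ has at most $(g+1)(8\Delta g+1)^\omega$ entries, a constant number. Each finite entry is a sum of at most $g$ numbers of the form $w_i(t,o')-w_i(t,o)$, so it has polynomially many possible values.

Signatures compose. Admissible labelings at the children $\mu$ of $\nu$ form an admissible labeling at $\nu$ exactly when $\sum_\mu\sigma_\mu\in I_\nu$. In that case $\sigma_\nu=\sum_\mu\sigma_\mu$, and
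\[
G_\nu(\delta,d)=\max\Big\{\sum_\mu G_\mu(\delta_\mu,d_\mu):\ \sum_\mu\delta_\mu=\delta,\ \ \sum_\mu d_\mu=d\Big\}.
\]

\medskip\noindent\emph{Counting.}
Define the \emph{mass} of a signature at $\nu$ as the sum of $\Pr[v]$ over all pairs $(v,x)$ having that signature. At a leaf, compute the masses by enumeration. At an internal node, enumerate the tuples of signatures of its at most four children. For each compatible tuple, add the product of its masses to the mass of the composed signature. This is correct because types are independent. All numbers involved have polynomial length.

At the root, $x$ is the optimum for $v$ exactly when $G(0,d)\le0$ for every $d$. Now run the computation keeping, at the leaf of bidder $i$, only the pair with type $t$ and label $o$. Deviations remain unrestricted. The total mass of the root signatures that pass the test is the probability that $v_i=t$ and the optimum gives her $o$. This equals $f_i(t)y_i(t,o)$. Repeating for all $i,t,o$ gives the interim rule.
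\end{proof}

\section{Settings With Large Public Projects}\label{s:neg}

\subsection{Small Witnesses}

A large project might sit inside a vastly larger market, where it would give no useful lower bound. We first rule this out.

\begin{lemma}\label{l:witness}
Suppose the public projects in $\Pi$ have unbounded size. Then there is a polynomial $p$ such that, for infinitely many $k$, some market in $\Pi$ has $k$ bidders with at most three options each, has description length at most $p(k)$, and contains a public project of size $k$.
\end{lemma}

\begin{proof}
Suppose first that ratio trades have unbounded size. Apply Lemma~\ref{l:trade} to one of size $k=|\alpha|+|\beta|$. The resulting market has one good. After rescaling, its nonzero usages have absolute values $|\alpha|$ and $|\beta|$, so it is small enough. In the remaining cases, Lemma~\ref{l:units} lets us assume that all usages are integers in $[-\Delta,\Delta]$ for a constant $\Delta$.

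Suppose next that irreducible trades have unbounded size. For a trade of size $k$ on $J$, consider the $J\times k$ matrix of its swap vectors. Replace $J$ by the at most $k$ goods in a row basis. The trade stays irreducible, and Lemma~\ref{l:trade} gives the market.

Finally, suppose that irreducible trades have size at most a constant $g$. Take any market with a project of size $k\ge2$. Delete the bidders for whom its two outcomes agree, and subtract their usage from the supply. Delete all non-null options that neither outcome uses. This passes to a face, so the project survives. Among goods with identical usages, keep one with the smallest supply, and delete unused goods. Round supplies down and cap them at $k\Delta$. By feasibility they are at least $-k\Delta$. It remains to bound the number of goods.

Let $c\le2k$ be the number of non-null options. View each good as a linear functional on $\Q^c$, and consider the matroid formed by these and the $c$ coordinate functionals. The functionals in a hyperplane of this matroid have a one-dimensional common kernel, spanned by a vector $z$ of coprime integers. Distinct hyperplanes have distinct kernels.

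Read $z$ as a multiset of swaps to and from $\nul$. It is a trade on the goods in the hyperplane. Any sub-trade lies in the same kernel, so the trade is irreducible and $\|z\|_1\le g$. There are thus at most $(2c+1)^g$ hyperplanes. A matroid of rank at least two has at least as many hyperplanes as rank-one flats~\cite{G70}. Each rank-one flat contains at most $2\Delta$ of our goods. So there are at most $2\Delta(4k+1)^g$ goods.
\end{proof}

For the rest of this section, fix one of these markets, and let $x^0,x^1$ be the endpoints of its project. They span a face of a $0/1$ polytope in dimension at most $3k$. So there are integer weights $u_i(o)$ of length polynomial in $k$ such that $x^0$ and $x^1$ are the only maximizers of $u(x)=\sum_iu_i(x_i)$. The market, $x^0$, $x^1$ and $u$ serve as advice.

We reduce from two quantities, where the $t_i$ are independent uniform signs:
\[
\Kh(c)=\E\Big|\sum_{i=1}^kt_ic_i\Big|,
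\qquad
\pi(c)=\Pr\Big[c_1+\sum_{i=2}^kt_ic_i>0\Big].
\]
The first is $\sharpP$-hard for integer vectors $c$~\cite[Lemma 4.4]{GNR}. For the second we take $c_1\in\frac12+\Z$ and the other entries integral. It is also $\sharpP$-hard, since its values at $c_1=\pm\frac12$ determine the number of solutions of a {\sc Partition} instance.

Suppose either quantity can be computed for our infinitely many $k$ in polynomial time, with the advice and a SAT oracle. Any function in $\sharpP$ reduces to it, using queries of dimension at most $\ell^d$ on inputs of length $\ell$, for some constant $d$. Padding queries with zeros gives polynomial-size circuits with SAT gates at the lengths $\ell=\lfloor k^{1/d}\rfloor$. This contradicts Hypothesis~\ref{h:hard}. If witnesses exist for every $k$, we get circuits at every length, and the polynomial hierarchy collapses.

\subsection{No Border's Theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}(b), first claim]
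Give each bidder two equally likely types, named $t=\pm1$. Their valuations do not affect $Y$. Let $\Lambda=2\|c\|_1+1$ and
\[
w_i(t,o)=\Lambda u_i(o)+t\,c_i\,\mathbf 1[o=x^1_i].
\]
At every profile the optimum is $x^0$ or $x^1$. Hence $h(w)=\Lambda u(x^0)+\Kh(c)/2$. By Lemma~\ref{l:h}, a generalized Border's theorem would let us compute this with a SAT oracle.
\end{proof}

\subsection{Computing and Running the Optimal Mechanism}

\begin{proof}[Proof of Theorem~\ref{t:main}(b), remaining claims]
Keep $\Lambda$ and $w$ as above. Put $H=2\Lambda\|u\|_1+2\|c\|_1+3$ and
\[
W_i(t,r)=H+w_i(t,x_i^r)\qquad(r\in\{0,1\}).
\]
Replace bidder $i$'s non-null options by options $(r,s)$ with $s=\pm1$, where $(r,s)$ is a variant of $x^r_i$. We call $r$ her \emph{role}. Type $t$ values $(r,s)$ at $W_i(t,r)$ if $s=t$, and at zero otherwise.

Consider the mechanism that maximizes welfare and charges everyone her reported value. It always gives a bidder a variant matching her report, so a lie earns a worthless option. It is therefore incentive compatible, and it extracts all the surplus. The optimal revenue is $kH+\Lambda u(x^0)+\Kh(c)/2$, which proves the claim about revenue.

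For the claim about running the mechanism, take $c$ as in the definition of $\pi=\pi(c)$. Let $\theta\in[0,1]$ be a multiple of $2^{-k}$. We make the outcome reveal whether $\pi>\theta$. Binary search then determines $\pi$.

Set $t_1=1$ and $\eta=2^{-k-3}$, and modify bidder~1 as follows. Her non-null options are the variants $(r,s)$ of $x_1^r$ with $s\in\{0,1,*\}$. She has two equally likely types $A$ and $B$, with values
\begin{align*}
A(r,s)&=W_1(1,r)-\eta s, & B(r,s)&=A(r,s)+2\eta\big(2^k(r-\theta)-s\big) &&(s\in\{0,1\}),\\
A(r,*)&=0, & B(r,*)&=W_1(1,r)+1.
\end{align*}
All of these are nonnegative. Call an outcome \emph{correct} at a profile if
\begin{itemize}
\item every bidder has the role $r^*=\mathbf 1[\sum_it_ic_i>0]$;
\item every bidder $i\ge2$ receives the variant matching her type; and
\item bidder~1 receives the variant $*$ exactly when her type is $B$.
\end{itemize}
Let $W^*$ be the expected welfare when outcomes are always correct and type $A$ always receives $s=0$.

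Consider any mechanism satisfying \eqref{eq:bic}. Let $\varepsilon$ be its probability of an incorrect outcome, and let $\rho$ be the probability that bidder~1 receives $s=1$ given type $A$. Apart from the term $-\eta s$ of type $A$, an incorrect outcome loses at least $1/2$ in welfare. To see this, note that a worthless option loses at least $1$ by the choice of $H$, and mixed roles lose at least $1$ by the choice of $\Lambda$. The wrong common role loses $|\sum_it_ic_i|\ge1/2$. Giving $B$ a variant other than $*$ loses at least $3/4$. So the expected welfare is at most
\[
W^*-\eta\rho/2-\varepsilon/2.
\]

Type $B$ can report $A$, and $A$ has nonnegative utility. So the utility of $B$ is at least the expectation of $B-A$ on the option given to $A$. On correct outcomes this difference equals $2\eta(2^k(r^*-\theta)-\mathbf 1[s=1])$. On incorrect ones it falls short of that expression by at most $2^{k+1}\eta=1/4$. Given $A$, incorrect outcomes have probability at most $2\varepsilon$. Together with individual rationality, this shows that $B$ has utility at least
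\[
2\eta\max\{0,\ 2^k(\pi-\theta)-\rho\}-\varepsilon/2.
\]
Revenue is welfare minus utilities, and $B$ has probability $1/2$. Hence the revenue is at most
\begin{equation}\label{eq:rev}
W^*-\frac\eta2\Big(\rho+2\max\{0,\ 2^k(\pi-\theta)-\rho\}\Big)-\frac\varepsilon4 .
\end{equation}

For every $\rho\in[0,1]$, this bound is attained with $\varepsilon=0$. Always choose a correct outcome, and give $A$ the variant $s=1$ with probability $\rho$. Charge each type its expected value, less a discount of $2\eta\max\{0,2^k(\pi-\theta)-\rho\}$ for $B$. The discount stops $B$ from reporting $A$. Every other lie earns a worthless option at a nonnegative price.

Thus an optimal mechanism minimizes the bracket in \eqref{eq:rev}. If $\pi\le\theta$, the unique minimizer is $\rho=0$. If $\pi>\theta$, then $2^k(\pi-\theta)\ge1$, and the unique minimizer is $\rho=1$. Every profile has positive probability. So one run of any optimal mechanism, on any profile where bidder~1 has type $A$, decides whether $\pi>\theta$. The answer does not depend on the coins, which we may therefore fix.
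\end{proof}

\section{Locating the Border in Specific Settings}\label{s:examples}

\subsection{A Test for Small Projects}

Call a technology \emph{$g$-splittable} if every multiset of swaps can be partitioned into groups of size at most $g$ so that, for each good, the net changes in usage of the groups are all nonnegative or all nonpositive. The operations of Definition~\ref{d:setting}, including the addition of variants, preserve this property. The argument for part~(iv) below is standard in the theory of Graver bases; see, for example,~\cite{EHK18}.

\begin{lemma}\label{l:split}
\begin{enumerate}
\item[(i)] Markets on a $g$-splittable technology contain no public project larger than $g$.
\item[(ii)] A technology without goods is $1$-splittable. Disjoint unions of $g$-splittable technologies are $g$-splittable.
\item[(iii)] Suppose each bidder has one non-null option, usages are $0$ or $1$, and the sets of users of any two goods are nested or disjoint. Then the technology is $2$-splittable.
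\item[(iv)] Adding a good with integer usages in $[-\Delta,\Delta]$ to a $g$-splittable technology gives a $4\Delta g^2$-splittable one.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose feasible outcomes $x,x'$ differ for more than $g$ bidders, and split the swaps leading from $x$ to $x'$. Apply one group to $x$ to obtain $z$, and all the other groups to $x$ to obtain $z'$. For each good, the usages of $z$ and $z'$ lie between those of $x$ and $x'$, so both outcomes are feasible. As incidence vectors, $z+z'=x+x'$. Hence $x$ and $x'$ do not span an edge.

(ii) is immediate.

(iii) Each swap admits or removes a bidder. Process the sets of users from smallest to largest. Within each set, pair as many unpaired admissions and removals as possible. Swaps that are never paired form singleton groups. For each set, the swaps still unpaired after it is processed all have one sign. Only their groups change the usage of that good.

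(iv) Split with respect to the old goods. Each group changes the usage of the new good by an integer in $[-C,C]$, where $C=2\Delta g$. By symmetry assume that the total change is nonnegative, and add dummy terms $-1$ until it is zero.

A zero-sum multiset of integers in $[-C,C]$ splits into zero-sum parts of size at most $2C$. To see this, set zeros aside as singletons. Order the rest by taking a positive term when the running sum is at most zero, and a negative term otherwise. The running sums lie in $\{-C+1,\dots,C\}$. So some nonempty block of at most $2C$ consecutive terms sums to zero. Remove it and repeat.

Now merge the groups in each part and drop the dummies. Each merged group has size at most $2Cg$ and a nonnegative change on the new good. The signs on the old goods are unaffected.
\end{proof}

The \emph{interaction graph} of a technology joins two goods if some bidder uses both, in the same option or in different ones.

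\begin{corollary}\label{c:pos}
Fix $d$ and $\Delta$. The conclusions of Theorem~\ref{t:main}(a) hold for technologies with integer usages in $[-\Delta,\Delta]$ in each of the following cases:
\begin{enumerate}
\item there are at most $d$ goods;
\item deleting at most $d$ goods leaves a hierarchy as in Lemma~\ref{l:split}(iii), possibly with variants;
\item the interaction graph has no path on $d$ vertices.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first two cases, apply Lemma~\ref{l:split}(iv) at most $d$ times. In the third, take a depth-first search forest of the interaction graph. It has depth less than $d$. Deleting the root of one of its trees splits the corresponding technology into a disjoint union, with one part per subtree and one part without goods. Induction on the depth, using parts~(ii) and~(iv), bounds the splittability. In all cases, part~(i) bounds the projects in the setting that these technologies generate.
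\end{proof}

\subsection{Unit-Demand and Single-Minded Bidders}

A unit-demand bidder has one non-null option for each good on her list. A single-minded bidder has one non-null option, which is a set of goods.

\begin{corollary}\label{c:paths}
Let $\mathcal G$ be a class of graphs closed under subgraphs. Consider either all unit-demand markets or all single-minded markets whose interaction graph lies in $\mathcal G$. Unless the polynomial hierarchy collapses, they have a generalized Border's theorem if and only if $\mathcal G$ omits some path.
\end{corollary}

\begin{proof}
If $\mathcal G$ omits a path, apply Corollary~\ref{c:pos}. Otherwise take goods $1,\dots,k+1$ in unit supply, and let bidder $l$ be interested in goods $l$ and $l+1$.

For unit-demand bidders, exactly two outcomes serve everyone and sell all the inner goods: everyone takes her left good, or everyone takes her right good. For single-minded bidders, exactly two outcomes sell all the inner goods: the odd bidders win, or the even bidders win. In both cases the two outcomes span a face. So witnesses exist for every $k$, and Section~\ref{s:neg} applies.
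\end{proof}

\subsection{Matroid Environments}

In a matroid environment the bidders are the elements of a matroid, and the feasible sets of winners are its independent sets. All projects have size at most two, yet graphical matroids are hard~\cite{GNR}. This is consistent with Theorem~\ref{t:main}, since changing the right-hand sides of the rank inequalities leaves the class of matroids. Known tools locate the border here as well. The dynamic program below follows Hlin\v en\'y's approach to the Tutte polynomial~\cite{H06}.

\begin{theorem}\label{t:matroid}
Let $\mathcal M$ be a minor-closed class of matroids representable over a fixed finite field, with each matroid given by a representation. Unless the polynomial hierarchy collapses, its environments have a generalized Border's theorem if and only if $\mathcal M$ omits the cycle matroid of some planar graph.
\end{theorem}

\begin{proof}
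Subtracting the weights of null options changes $h$ by an easily computed constant. So let $w_i(v_i)$ be the weight of serving bidder $i$. The greedy algorithm gives
\[
h(w)=\int_0^\infty\E\big[\operatorname{rank}\{i:w_i(v_i)>\tau\}\big]\,d\tau ,
\]
and the integrand has polynomially many steps. Computing $h$ is thus equivalent to computing the expected rank of a set whose elements are present independently.

Suppose $\mathcal M$ omits a planar cycle matroid. Theorems~\ref{t:grid} and~\ref{t:os} give a rooted binary decomposition whose interfaces $I_\nu$ have bounded dimension. Let $S_\nu$ be the span of the present elements below $\nu$. Record the distribution of the pair $(\dim S_\nu,\,T_\nu)$, where $T_\nu=S_\nu\cap I_\nu$. The field is finite, so this pair has $O(n)$ possible values. For a node $\nu$ with children $1$ and $2$,
\[
S_1\cap S_2=T_1\cap T_2
\qquad\text{and}\qquad
T_\nu=(T_1+T_2)\cap I_\nu .
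\]
So the distributions can be combined from the leaves upward, and Lemma~\ref{l:h} gives a generalized Border's theorem.

Otherwise, adding an always-present edge $st$ to a graph raises the expected rank by the probability that $s$ and $t$ are disconnected. Provan~\cite{P86} showed that this probability is $\sharpP$-hard to compute even for undirected graphs that remain planar when $st$ is added. By Lemma~\ref{l:h} and Toda's theorem~\cite{T91}, a generalized Border's theorem would collapse the polynomial hierarchy.
\end{proof}

\end{document}
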